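# Convergence of the piecewise linear Dziuk and BGN methods for mean curvature flow of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two classical parametric finite element methods for mean curvature flow converge in their original form, with flat simplices and no stabilization or added evolution equations. Dziuk's method is treated in every dimension and codimension, and the Barrett–Garcke–Nürnberg (BGN) method for hypersurfaces of every dimension. On arbitrary quasi-uniform meshes the Hausdorff error is $O(\tau+h^2|\log h|)$ and the maximum error of the tangent planes is $O(\tau+h)$. These bounds hold on any compact interval of smooth existence if $\tau\ge C_0h^2$ (Dziuk) or $\tau\ge h^2|\log h|^2$ (BGN). For smaller steps, Dziuk's method converges as long as its mesh stays regular, which it does for a time independent of $h$ and $\tau$. An example with lumped mass shows that the mesh can then collapse before the flow becomes singular.

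## 1. Introduction

### 1.1 The methods

Let $\Gamma(t)\subset\mathbb R^n$, $0\le t\le T$, be a smooth mean curvature flow of closed, connected, embedded submanifolds of dimension $d$, where $1\le d<n$. Write $H$ for the mean curvature vector, $P$ and $Q=I-P$ for the tangential and normal projections, and $\Pi(\cdot,t)$ for the closest point projection onto $\Gamma(t)$.

Let $M$ be a simplicial polyhedron with vertices on $\Gamma(0)$, whose simplices have diameter at most $h$ and inradius at least $ch$. As usual, assume that $\Pi(\cdot,0):M\to\Gamma(0)$ is a bi-Lipschitz homeomorphism. Let $S_h$ be the space of continuous piecewise affine functions on $M$, with hat functions $\phi_i$ and nodal interpolation $I_h$. A subscript $i$ denotes a nodal value.

A mesh $x\in S_h^n$ is **$\Lambda$-regular** if the singular values of its differential lie in $[\Lambda^{-1},\Lambda]$ on every simplex. Set

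$$a_x(u,\varphi)=\int_{x(M)}\nabla u:\nabla\varphi,\qquad m_x(u,\varphi)=\int_{x(M)}u\cdot\varphi\quad\text{or}\quad\int_{x(M)}I_h(u\cdot\varphi),$$

with gradients taken on $x(M)$. Both the exact and the lumped mass are allowed. Let $t_k=k\tau$ and $x^0=\mathrm{id}_M$. Dziuk's method [10] is

$$\tau^{-1}m_{x^k}(x^{k+1}-x^k,\varphi)+a_{x^k}(x^{k+1},\varphi)=0\qquad\forall\varphi\in S_h^n.\tag{1.1}$$

For $n=d+1$, let $\nu_x$ be the unit normal of $x(M)$ and put

$$\mu_i=\int_{x(M)}\phi_i,\qquad \omega_i=\frac1{\mu_i}\int_{x(M)}\phi_i\nu_x,\qquad b_x(u,\varphi)=\sum_i\mu_i(u_i\cdot\omega_i)(\varphi_i\cdot\omega_i).$$

After elimination of the discrete curvature, the BGN method [5] is

$$\tau^{-1}b_{x^k}(x^{k+1}-x^k,\varphi)+a_{x^k}(x^{k+1},\varphi)=0\qquad\forall\varphi\in S_h^n.\tag{1.2}$$

### 1.2 Previous results

Convergence of (1.1) and (1.2) for surfaces is a long-standing problem; see [6, §4.7.1]. The best results known to us are the following.

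* **Dziuk's method.** Linear elements have been analysed for curves [11, 23], and a stabilized variant for curves in [1]. For surfaces in $\mathbb R^3$, B. Li [17] proved semidiscrete convergence for elements of degree at least 6. Bai and B. Li [2] proved fully discrete convergence for degree at least 3.
* **The BGN method.** For curves, a stabilized version was treated in [3], and the original method by Y. Li [19] and Rao [22]. For surfaces, Y. Li [20] proved convergence of the exactly integrated isoparametric version of degree at least 6, with $\tau\simeq h^2$.
* **Other methods.** Kovács, B. Li and Lubich [16] obtained a convergent method of degree at least 2 by also discretizing evolution equations for the normal and the curvature. Binz and Kovács [7] extended this approach to arbitrary codimension. B. Li and Tang [18] reached linear elements for the semidiscrete enlarged system of [16] in $\mathbb R^3$. Further reformulations are analysed in [8, 14].

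None of these results covers (1.1) or (1.2) for $d\ge2$.

### 1.3 New results

Fix $\gamma\in(0,1]$. Throughout,

$$0<\tau\le h^\gamma,\qquad \ell=|\log h|.$$

Constants may depend on the flow, on $\gamma$ and on the shape constant of $M$, but not on $h$, $\tau$ or $k$. Define

$$y^k=I_h\Pi(x^k,t_k),\qquad Y^k=\Pi(y^k,t_k).$$

We say that **the error bounds hold at level $k$** if $Y^k:M\to\Gamma(t_k)$ is a uniformly bi-Lipschitz homeomorphism,

$$\|x^k-Y^k\|_{L^\infty}\le C(\tau+\ell h^2),\qquad \|x^k-Y^k\|_{W^{1,\infty}}\le C(\tau+h),\tag{1.3}$$

and, when $t_{k+1}\le T$,

$$\max_i\Big|Q(y_i^k)\frac{x_i^{k+1}-x_i^k}{\tau}-H(y_i^k)\Big|\le \frac{C\ell(\tau+h)}{\sqrt{t_{k+1}}}.\tag{1.4}$$

For small $h$, (1.3) implies that $x^k(M)$ is embedded. It also bounds the Hausdorff distance and the error of the tangent planes.

**Theorem 1 (Dziuk's method, any dimension and codimension).**

(a) There are $C_0$ and $\Lambda$ such that, for small $h$ and $\tau\ge C_0h^2$, scheme (1.1) is uniquely solvable, its meshes are $\Lambda$-regular, and the error bounds hold for all $t_k\le T$.

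(b) There is $T_0>0$, independent of $h$ and $\tau$, such that the same conclusions hold for $t_k\le T_0$ with no lower bound on $\tau$.

(c) For every $\Lambda$ there are $h_0$ and $C$ with the following property. If $h\le h_0$, $t_N\le T$, and $x^0,\dots,x^N$ are $\Lambda$-regular, then the error bounds hold for $k\le N$. No lower bound on $\tau$ is needed.

Parts (b) and (c) also hold, with $\tau=0$, for the semidiscrete method $m_x(\dot x,\varphi)+a_x(x,\varphi)=0$.

**Theorem 2 (BGN method).** Let $n=d+1$. There is $\Lambda$ such that, for small $h$ and $\tau\ge \ell^2h^2$, scheme (1.2) is uniquely solvable, its meshes are $\Lambda$-regular, and the error bounds hold for all $t_k\le T$.

**Proposition 3.** Consider (1.1) with lumped mass for the unit circle, or for the product of two unit circles in $\mathbb R^4$, and let $3/8<T<1/2$. There are quasi-uniform initial meshes such that, if $\tau=o(h^2)$, the meshes are not uniformly regular on $[0,T]$. The semidiscrete solution breaks down at a time tending to $3/8$.

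So the order $h^2$ in Theorem 1(a) is sharp for the lumped scheme. We do not claim sharpness for the exact mass, and we do not treat BGN steps smaller than $\ell^2h^2$.

### 1.4 Idea of the proof

As in [2], we compare the numerical surface with its own projection onto the exact surface. Let $\eta$ be the slope of the one over the other. The rough part of the tangential force is the divergence of a field of size $\eta^2$. For linear elements $\eta$ is at best of order $h$, and for small steps the mesh then deforms at the rate $\eta^2/h^2$. The problem is therefore critical, and even a logarithmic loss in $\eta$ is too much.

We prove $\eta\le C(h+\tau)$ with a constant that depends on the shape of the meshes but not on their speed. The proof combines discrete smoothing over a short time window with a second-order distance estimate obtained by duality. For $\tau\gg h^2$, the implicit stiffness term then damps the tangential force. The BGN method needs in addition an exact cancellation involving its vertex normals.

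## 2. Geometric preliminaries

Write $|u|_0=\|u\|_{L^\infty}$ and $|u|_1=\|u\|_{W^{1,\infty}}$. For a linear functional on the finite element space, put

$$|F|_0=\sup_\psi\frac{|F(\psi)|}{\|\psi\|_{L^1}},\qquad |F|_{-1}=\sup_\psi\frac{|F(\psi)|}{\|\psi\|_{W^{1,1}}}.$$

Set $\lambda=\tau+h^2$, $\ell_\tau=\log(2+\tau/h^2)$, and

$$e^k=x^k-y^k,\qquad \rho^k=y^k-Y^k,\qquad U^k=e^k+\rho^k,$$

$$\eta_k=h+\tau+|e^k|_1,\qquad D_k=|e^k|_0+\tau+\sqrt\lambda\,\eta_k.$$

Fix $\Lambda,B,E\ge1$. Call level $k$ **good** if $x^k$ is $\Lambda$-regular, $Y^k$ is defined and is a bi-Lipschitz homeomorphism, and

$$\eta_k\le E(h+\tau),\qquad \ell_\tau\eta_k\le B\sqrt\lambda.\tag{2.1}$$

**Convention on constants.** In Sections 2–5, the constants in $\lesssim$ and $O(\cdot)$ may depend on $\Lambda$ and $B$, but not on $E$. The threshold for "small $h$" may depend on all three. The symbol $o(1)$ refers to $h\to0$, uniformly in $\tau$ and $k$.

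We have $\ell_\tau\lesssim\ell$ and $\eta^2\lesssim\sqrt\lambda\,\eta\le D\lesssim\eta$. Any fixed power of $\ell$ times $\eta$ or $\sqrt\lambda$ is $o(1)$. For BGN we always use the lumped $m_x$ and assume $\tau\ge\ell^2h^2$. Then $\lambda\simeq\tau$ and, since $\log(2+s)/s$ is decreasing,

$$\eta/\sqrt\tau=o(1),\qquad \ell\ell_\tau\eta^2/\tau=o(\ell^{-1/2}).\tag{2.2}$$

Fix a good level and drop its index. For small $h$, $y$ is $2\Lambda$-regular. The second derivatives of $Y$ on each simplex are bounded, and $\rho=I_hY-Y$. Hence

$$|\rho|_0+h|\rho|_1\le C(\Lambda)h^2,\tag{2.3}$$

and the bi-Lipschitz constant of $Y$ depends only on $\Lambda$.

We use $Y$ to identify functions on $M$ with functions on $\Gamma=\Gamma(t_k)$. Then $x=\mathrm{id}+U$, and the $L^p$ and $W^{1,p}$ norms at all good levels are uniformly equivalent. Let $(\cdot,\cdot)$, $a$ and $m$ be the $L^2$ product, the Dirichlet form and the chosen (exact or lumped) mass form on $\Gamma$. We add a subscript $k$ when needed.

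For a smooth field $f$ and finite element functions $u,\psi$, elementwise interpolation gives, for $1\le p\le\infty$,

$$\|(1-I_h)(f\psi)\|_{L^p}+h\|(1-I_h)(f\psi)\|_{W^{1,p}}\lesssim h^2\|\psi\|_{W^{1,p}},\tag{2.4}$$

$$|m(u,\psi)-(u,\psi)|\lesssim h^2|\nabla u|_0\|\nabla\psi\|_{L^1}.\tag{2.5}$$

We use the usual inverse inequalities freely.

Since $P\rho=0$ and $I_h(Pe)=0$,

$$|U|_0\lesssim D,\qquad |U|_1\lesssim\eta,\qquad |PU|_1\lesssim h\eta.\tag{2.6}$$

The metric induced by $x$ differs from that of $\Gamma$ by $O(|PU|_1+|U|_0+|U|_1^2)=O(D)$. Thus

$$|(m_x-m)(u,\cdot)|_0\lesssim D|u|_0,\qquad |(a_x-a)(u,\cdot)|_{-1}\lesssim D|u|_1.\tag{2.7}$$

The maps $P_h=I_hP$ and $Q_h=I_hQ$ are complementary projections on $S_h^n$, bounded in $L^p$ and $W^{1,p}$. They satisfy

$$\begin{aligned}|m(u,Q_h\psi)-m(Q_hu,\psi)|&\lesssim h|u|_0\|\psi\|_{L^1},\\ |a(u,Q_h\psi)-a(Q_hu,\psi)|&\lesssim\min\{|u|_0\|\psi\|_{W^{1,1}},\ |u|_1\|\psi\|_{L^1}\},\end{aligned}\tag{2.8}$$

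and likewise for $P_h$. Indeed, (2.4) and the inverse inequality allow us to replace $Q_h$ by $Q$. The exact mass commutator then vanishes, and the lumped one vanishes already for $Q_h$. The stiffness commutator becomes

$$\sum_j\int_\Gamma\partial_ju\cdot(\partial_jQ)\psi-(\partial_jQ)u\cdot\partial_j\psi,\tag{2.9}$$

and either derivative can be moved by integration by parts. Here $\partial_j$ refers to a local orthonormal frame $\mathsf e_j$.

Finally, for two good levels put $\theta_{jk}=|t_j-t_k|+|y^j-y^k|_1$. By smoothness of $\Pi$, the function $Y^j-Y^k$ and its first two derivatives on each simplex are $O(\theta_{jk})$. Therefore

$$|\rho^j-\rho^k|_1\lesssim h\theta_{jk},\quad |(m_j-m_k)(u,\cdot)|_0\lesssim\theta_{jk}|u|_0,\quad |(a_j-a_k)(u,\cdot)|_{-1}\lesssim\theta_{jk}|u|_1.\tag{2.10}$$

## 3. Linear maximum-norm estimates

We work at one good level. **The constants in this section do not depend on $B$.** Lemmas 4 and 5 are analogues of classical Euclidean estimates [4, 21]. We prove the forms we need.

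Let $|\arg z|\le3\pi/4$ and $\sigma=|z|^{1/2}\ge1/2$. We use the following standard facts about the smooth closed manifold $\Gamma$, all uniform in $t$. First,

$$\|\nabla^2u\|_{L^2}+\sigma\|\nabla u\|_{L^2}\lesssim\|(z-\Delta)u\|_{L^2}.\tag{3.1}$$

Second, at points at distance $\varrho>0$, the kernel $G$ of $(z-\Delta)^{-1}$ satisfies

$$\sigma|G|\lesssim\varrho^{1-d}e^{-c\sigma\varrho},\qquad |\nabla_1^i\nabla_2^jG|\lesssim\varrho^{2-d-i-j}e^{-c\sigma\varrho}\quad(1\le i+j\le3).\tag{3.2}$$

For $d\ge2$, these follow by Laplace transformation from the Gaussian derivative bounds for the parabolic operators $\partial_s-e^{i\theta}\Delta$, $|\theta|\le3\pi/8$; see [12]. For $d=1$ the kernel is explicit.

**Lemma 4.** Put $L=\sigma^{-1}+h$ and $l=\log(2+1/(\sigma h))$. Let $q$ be Lipschitz and let $w\in S_h$ (complexified) solve

$$z\,m(w,\psi)+a(w,\psi)=F_0(\psi)+F_1(\psi)+a(q,\psi)\qquad\forall\psi\in S_h.$$

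Then

$$\begin{aligned}\sigma^2L\,|w|_0&\lesssim L|F_0|_0+|F_1|_{-1}+|q|_1,\\ \sigma^2L^2|w|_1&\lesssim L|F_0|_0+l\,|F_1|_{-1}+|q|_1.\end{aligned}$$

For $z=1/\tau$, note that $L\simeq\sqrt\lambda$ and $l\simeq\ell_\tau$.

*Proof.* **Step 1: $\sigma h\ge c_0$, for any fixed $c_0>0$.** Divide the system matrix by $\sigma^2h^d$. The result has bounded entries and couples only neighbouring vertices. After multiplication by $e^{-i\arg z/2}$, it is uniformly coercive in the Euclidean norm.

Conjugation by $\exp(\alpha\,\mathrm{dist}(\cdot,i))$, where $\mathrm{dist}$ is the graph distance, changes this matrix by $O(\alpha)$. Hence the entries of its inverse decay exponentially (cf. [9]). Graph balls grow polynomially, so the inverse has bounded absolute row sums.

Thus $\sigma^2|w|_0\lesssim|F|_0$ for the full right-hand side $F$, and inverse inequalities give both claims. The same argument for the mass matrix gives

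$$|f|_0\simeq|m(f,\cdot)|_0\qquad(f\in S_h).\tag{3.3}$$

**Step 2: stability of the Galerkin projection.** Let $r=Kh$ with $K$ large, and suppose $\sigma r\le1$. Constants in this step are independent of $K$. Put

$$[u]=\sup_{p\in\Gamma}r^{-d/2}\|u\|_{L^2(\mathbb B(p,r))}.$$

For $u\in H^1(\Gamma)$, let $u_h$ be its Galerkin projection for the form $a_z=z(\cdot,\cdot)+a$. Set

$$\xi=u-u_h,\qquad \mathcal N=[\nabla\xi]+\sigma[\xi],\qquad \mathcal U=[\nabla u]+\sigma[u].$$

We claim that $\mathcal N\lesssim\mathcal U$.

Let $f$ be supported in $\mathbb B=\mathbb B(p,4r)$ with $\|f\|_{L^2}=r^{-d/2}$, and let $\varphi=(z-\Delta)^{-1}f$. Let $\varphi_h$ be an element-based Scott–Zhang interpolant of $\varphi$. Its usual local first- and second-order error bounds hold on $\Gamma$: compare $\varphi$ locally with an ambient affine function, which $I_h$ reproduces up to the error (2.3).

Cover $\Gamma$ by balls $\mathbb B_j$ of radius $r$ whose doubles have bounded overlap. Then

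$$|(\xi,f)|=|a_z(\xi,\varphi-\varphi_h)|\lesssim h\mathcal N\sum_jr^{d/2}\big\||\nabla^2\varphi|+\sigma|\nabla\varphi|\big\|_{L^2(2\mathbb B_j)}.$$

The balls centred within $10r$ of $p$ contribute $O(1)$ to the sum, by (3.1). On the others, (3.2) bounds the integrand by $C\varrho^{-d}e^{-c\sigma\varrho}$, where $\varrho$ is the distance to $p$. If $\int f=0$, the bound improves to $Cr\varrho^{-d-1}$. The sum is therefore $O(\log(2+1/(\sigma r)))$ in general and $O(1)$ when $\int f=0$.

Write $\|\cdot\|=r^{-d/2}\|\cdot\|_{L^2(\mathbb B)}$, and denote means over $\mathbb B$ by a subscript. We have shown

$$[\xi]\lesssim h\log(2+1/(\sigma r))\,\mathcal N,\qquad \|\xi-\xi_{\mathbb B}\|\lesssim h\mathcal N.\tag{3.4}$$

In particular $\sigma[\xi]\lesssim\mathcal N/K$. For $g=u_h-(u_h)_{\mathbb B}$, (3.4) and Poincaré's inequality for $u$ give

$$\|\nabla g\|\lesssim\mathcal N+\mathcal U,\qquad r^{-1}\|g\|\lesssim\mathcal U+\mathcal N/K.$$

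Take a cutoff $\chi$ at scale $r$, equal to 1 on $\mathbb B(p,r)$ and supported in $\mathbb B(p,2r)$. The function $\psi=I_h(\chi^2\bar g)$ satisfies $\|\psi\|\lesssim\|g\|$ and

$$\|\nabla(\psi-\chi^2\bar g)\|\lesssim K^{-1}(\|\nabla g\|+r^{-1}\|g\|).$$

Insert it in $a(g,\psi)=a(u,\psi)+z(\xi,\psi)$. Since $\sigma\le1/r$, we obtain

$$\|\chi\nabla g\|^2\lesssim(\mathcal N+\mathcal U)(\mathcal U+\mathcal N/K).$$

Taking the supremum over $p$ bounds $\mathcal N^2$ by the same expression. Fixing $K$ large proves the claim.

**Step 3: exact mass, $\sigma h\le1/K$.** With $K$ fixed, $[\cdot]$ is equivalent to the maximum norm on finite element functions and on their gradients. By Hahn–Banach it suffices to treat the right-hand sides $(f,\psi)$, $(g,\nabla\psi)$ and $a(q,\psi)$, with $f,g$ bounded. In each case $w=u_h$, where $u$ solves the continuous problem.

In the first case, (3.2) gives $\mathcal U\lesssim\sigma^{-1}|f|_0$.

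In the second case, (3.2) gives $\sigma|u|_0\lesssim|g|_0$. Moreover $[\nabla u]\lesssim l|g|_0$: use the energy estimate for the part of $g$ in $\mathbb B(p,2r)$ and (3.2) for the rest. Step 2 now gives $|w|_1\lesssim l|g|_0$. By (3.4),

$$|w|_0\lesssim(\sigma^{-1}+hl^2)|g|_0\lesssim\sigma^{-1}|g|_0.$$

In the third case, $\sigma|u|_0\lesssim|q|_1$ as before. Also

$$\nabla u(p)=\nabla q(p)-z\int_\Gamma\nabla_1G(p,p')\,(q(p')-q(p))\,dp',$$

so $\mathcal U\lesssim|q|_1$. Step 2 gives the assertions in the first and third cases.

**Step 4: lumped mass.** By (2.5), lumping adds a term with $|F_0|_0\lesssim\sigma^2h|w|_1$. For $\sigma h\le c_0$ with $c_0$ small, it is absorbed in the second estimate. The first estimate then follows because $\sigma hl\lesssim1$. Step 1 covers the remaining $z$. ∎

Identify $f\in S_h$ with $m(f,\cdot)$, which is consistent by (3.3). Define

$$m(Af,\psi)=a(f,\psi)+m(f,\psi),\qquad S=(1+\tau A)^{-1},\qquad |f|_{\pm2}=|A^{\pm1}f|_0.$$

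**Lemma 5.** The estimate

$$|S^jf|_\alpha\lesssim(j\tau+h^2)^{-(\alpha-\alpha')/2}|f|_{\alpha'}$$

holds for $j\ge1$ if $(\alpha,\alpha')$ is one of $(0,0),(1,1),(1,0),(0,-1),(2,1)$. For $j\ge2$ it also holds for all integers $-2\le\alpha'\le0\le\alpha\le2$. In addition, $|Sf|_1\lesssim\ell\lambda^{-1}|f|_{-1}$.

*Proof.* For the first four pairs, Lemma 4 with $z+1$ in place of $z$ gives

$$|(z+A)^{-1}f|_\alpha\lesssim|z|^{-1+(\alpha-\alpha')/2}|f|_{\alpha'}\qquad(|\arg z|\le3\pi/4).$$

For the pair $(1,1)$, use that $f-(z+1)(z+A)^{-1}f$ solves the problem with $q=f$.

Insert these bounds in

$$S^j=\frac1{2\pi i}\int(1-\tau z)^{-j}(z+A)^{-1}dz.$$

The contour consists of the rays $\arg z=\pm3\pi/4$, joined through the positive axis by an arc of radius $1/(2j\tau)$. On it, $|1-\tau z|^{-j}\lesssim(1+j\tau|z|)^{-1}$. This gives the four estimates with $j\tau$ in place of $j\tau+h^2$. If $j\tau\le h^2$, use the pair $(0,0)$ and inverse inequalities for $(1,0)$ and $(0,-1)$.

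The pair $(2,1)$ follows from $(0,-1)$, since $|Af|_{-1}\lesssim|f|_1$. The equivalent pairs $(2,0)$ and $(0,-2)$ follow by composition if $j\ge2$. For $j=1$ they follow from $AS=(1-S)/\tau$ and $|Af|_0\lesssim h^{-2}|f|_0$. The remaining pairs follow by composing through the index 0. The last assertion is Lemma 4 with $z=1+1/\tau$. ∎

**Lemma 6.** If $w=P_hw$ and $a(w,\varphi)=F_0(\varphi)+F_1(\varphi)$ for all $\varphi=P_h\varphi$, then

$$|w|_1\lesssim|F_0|_0+\ell|F_1|_{-1}.$$

*Proof.* A constant vector $c$ is normal to $\Gamma$ at a maximum point of $p\mapsto c\cdot p$. By compactness,

$$|c|\lesssim\|Qc\|_{L^2}.\tag{3.5}$$

Apply this to the mean of $w$. Poincaré's inequality and $\|Qw\|_{L^2}\lesssim h^2\|w\|_{H^1}$ give $\|w\|_{H^1}^2\lesssim a(w,w)$. Hence $\|w\|_{L^2}\lesssim|F_0|_0+|F_1|_{-1}$.

By (2.8), for every $\psi\in S_h^n$,

$$a(w,\psi)=(F_0+F_1)(P_h\psi)+O(|w|_1\|\psi\|_{L^1}).$$

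Add $\sigma^2m(w,\psi)$ to both sides. For $1\le\sigma\le1/h$, Lemma 4 gives

$$|w|_1\lesssim|F_0|_0+\ell|F_1|_{-1}+\sigma^{-1}|w|_1+\sigma|w|_0.$$

Fix $\sigma$ large, and then use $|w|_0\le\epsilon|w|_1+C_\epsilon\|w\|_{L^2}$. ∎

## 4. One time step

For Dziuk's method put $V=H$ and $c_x=m_x$. For BGN put $c_x=b_x$, and define $V$ on $\Gamma(t)$ by

$$QV=H,\qquad P\Delta V=0.$$

This is the velocity of Hu and B. Li [13]. By (3.5), $a$ is coercive on tangential fields. Hence $V$ exists, is unique, and is smooth in space and time by elliptic regularity.

Fix a good level $k$ with $t_{k+1}\le T$, and set $w=x^{k+1}-x^k-\tau I_hV$. Both schemes take the form

$$\tau^{-1}c_x(w,\varphi)+a_x(w,\varphi)=F(\varphi):=-c_x(I_hV,\varphi)-a_x(x+\tau I_hV,\varphi).\tag{4.1}$$

Call a functional **admissible** if it equals $R_0+R_1$ with

$$|R_0|_0\lesssim\eta,\qquad |R_0|_{-1}\lesssim D,\qquad |R_1|_{-1}\lesssim\sqrt\lambda\,\eta.$$

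If $\mathcal L$ is a first-order differential operator with smooth coefficients, then $(\mathcal LU,\cdot)$ is admissible, by (2.6) and integration by parts.

**Lemma 7.** The functional $F+a(U,Q_h\,\cdot)$ is admissible. For BGN, moreover,

$$|F(\varphi)|\lesssim\eta^2\|\varphi\|_{W^{1,1}}\qquad\text{if }\varphi=P_h\varphi.\tag{4.2}$$

*Proof.* Write $\equiv$ for equality up to $O(\eta^2\|\varphi\|_{W^{1,1}})$. The integrand of $a_x(x,\varphi)$ on $\Gamma$ is smooth in $\nabla U$ and linear in $\nabla\varphi$. We expand it to first order in $U$.

By density, the linear term can be computed for smooth $U$. Then $a_x(x,\varphi)=-\int H_x\cdot\varphi\,dA_x$, where $H_x$ is the mean curvature vector of $x$. The area element has variation $\operatorname{div}U$. Differentiating $H_x=\Delta_xx$ and $H_x\cdot\partial_jx=0$ gives

$$Q\dot H=Q\Delta U-2\sum_{i,j}(\partial_iU\cdot\mathsf e_j)\,\mathrm{II}_{ij},\qquad \dot H\cdot\mathsf e_j=-H\cdot\partial_jU,$$

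where $\mathrm{II}$ is the second fundamental form. (A tangential identity of this kind is also used in [20].) Using (2.4) to replace $Q$ by $Q_h$ in the leading term, we obtain

$$a_x(x,\varphi)\equiv-(H,\varphi)+a(U,Q_h\varphi)+(\mathcal LU,Q\varphi)+(H,\partial_{P\varphi}U)\tag{4.3}$$

for a smooth first-order operator $\mathcal L$. By (2.5) and (2.7),

$$\tau a_x(I_hV,\varphi)\equiv-\tau(\Delta V,\varphi),\qquad m_x(I_hH,\varphi)\equiv(H,\varphi)+O(D\|\varphi\|_{L^1}).$$

This proves the lemma for Dziuk's method.

For BGN, let $\nu$ be the unit normal of $\Gamma$. Then $\nu_x=\nu-\sum_j(\nu\cdot\partial_jU)\mathsf e_j+O(\eta^2)$. Since $\omega_i$ is an average of unit vectors within $O(\eta)$ of $\nu_i$,

$$\omega_i-\nu_i=O(\eta),\qquad \omega_i\cdot\nu_i=1+O(\eta^2).\tag{4.4}$$

For $\zeta\in S_h^n$ we have exactly $\sum_i\mu_i\omega_i\cdot\zeta_i=\int_{x(M)}\nu_x\cdot\zeta$. With (2.4), this gives

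$$\sum_i\mu_i(\omega_i-\nu_i)\cdot\zeta_i=-(\nu,\partial_{P\zeta}U)+O(\eta^2\|\zeta\|_{W^{1,1}}).\tag{4.5}$$

Expand $b_x(I_hV,\varphi)$ in $\omega_i-\nu_i$, and apply (4.5) with $\zeta=I_h\big((H\cdot\nu)\varphi+(\varphi\cdot\nu)V\big)$. The result is

$$b_x(I_hV,\varphi)\equiv m_x(I_hH,\varphi)-(H,\partial_{P\varphi}U)-(\partial_{PV}U,Q\varphi).$$

This proves admissibility.

The middle term here cancels the last term of (4.3). If $\varphi=P_h\varphi$, then $Q_h\varphi=0$ and $m_x(I_hH,\varphi)=0$. Because $H$ and $\Delta V$ are normal, every other remaining term pairs a bounded function with $Q\varphi$. Since $\|Q\varphi\|_{L^1}\lesssim h^2\|\varphi\|_{W^{1,1}}$, (4.2) follows. ∎

Define

$$w^\perp=Q_hw,\qquad w^\top=P_hw,\qquad r=e^{k+1}-e^k-w^\perp,\qquad v=v_k=\frac{|w^\top|_1+|r|_1}{\tau}.$$

The number $v$ bounds the error in the mesh velocity, because

$$y^{k+1}-y^k=\tau I_hV+w^\top-r.\tag{4.6}$$

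**Lemma 8.** The step is uniquely solvable, $|e^{k+1}|_0\lesssim\eta$, and $|r|_0\lesssim\tau(1+v)\eta$. Moreover,

$$v\lesssim\ell_\tau\eta/\sqrt\lambda\qquad\text{(Dziuk)},\tag{4.7}$$

$$\tau v\lesssim\ell\ell_\tau\eta^2+(\ell+\eta/\tau)|w^\perp|_0\qquad\text{(BGN)}.\tag{4.8}$$

For both methods and all $\psi\in S_h^n$,

$$\tau^{-1}m_k(e^{k+1}-e^k,\psi)+a_k(e^{k+1}+\rho^k,\psi)=R^k(\psi),\tag{4.9}$$

where $R^k=R_0^k+R_1^k$ satisfies

$$|R_0^k|_0\lesssim(1+v)\eta,\qquad |R_1^k|_{-1}\lesssim\sqrt\lambda\,\eta,\tag{4.10}$$

$$|R^k(\psi)|\lesssim(1+v)D\|\psi\|_{W^{1,1}}+\big(h|w^\perp|_0/\tau+\tau v^2\big)\|\psi\|_{L^1}.\tag{4.11}$$

*Proof.* Dziuk's system is positive definite. A solution of the homogeneous BGN system is a constant vector orthogonal to all $\omega_i$, so it vanishes by (3.5) and (4.4).

Testing (4.1) with $Q_h\psi$ gives

$$\tau^{-1}m(w^\perp,\psi)+a(w^\perp,\psi)=F(Q_h\psi)+F_m(\psi)+F_a(\psi),\tag{4.12}$$

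where

$$F_m(\psi)=\tau^{-1}\big(m(w^\perp,\psi)-c_x(w,Q_h\psi)\big),\qquad F_a(\psi)=a(w^\perp,\psi)-a_x(w,Q_h\psi).$$

By (2.7) and (2.8),

$$|F_a(\psi)|\lesssim(\eta|w|_1+|w^\perp|_0)\|\psi\|_{W^{1,1}}+|w^\top|_1\|\psi\|_{L^1}.\tag{4.13}$$

By Lemma 7, $|F|_{-1}\lesssim\eta$.

**Step 1: Dziuk's method.** Put $W=\frac{\sqrt\lambda}{\tau}|w|_0+\frac{\lambda}{\tau\ell_\tau}|w|_1$. Lemma 4, applied to (4.1) with the perturbations (2.7), gives $W\lesssim\eta+\ell_\tau\eta W$. Thus $W\lesssim\eta$. In particular $|w|_0\lesssim\tau$, by (2.1).

Now test (4.1) with $P_h\psi$. The term $a(U,Q_hP_h\psi)$ vanishes. Lemma 7, (2.7) and (2.8) give $\tau^{-1}m(w^\top,\cdot)+a(w^\top,\cdot)=F_0+F_1$, with

$$|F_0|_0\lesssim\eta+(h+D)|w|_0/\tau\lesssim\eta,\qquad |F_1|_{-1}\lesssim\sqrt\lambda\,\eta+\eta|w|_1+|w|_0\lesssim\sqrt\lambda\,\eta.$$

By Lemma 4,

$$|w^\top|_0\lesssim\tau\eta,\qquad |w^\top|_1\lesssim\tau\ell_\tau\eta/\sqrt\lambda.\tag{4.14}$$

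It follows that

$$|F_m|_0\lesssim(h+D)|w|_0/\tau\lesssim h|w^\perp|_0/\tau+D\lesssim\eta.\tag{4.15}$$

**Step 2: the BGN method.** By (2.7) and (4.4),

$$\tau F_m(\psi)=-\sum_i\mu_i(\nu_i\cdot\psi_i)(\omega_i-\nu_i)\cdot w_i^\top+O(D|w|_0\|\psi\|_{L^1}).$$

Estimate the sum either directly, or by (4.5) and integration by parts. This gives

$$|F_m|_0\lesssim\eta|w|_0/\tau,\qquad |F_m|_{-1}\lesssim D(|w^\perp|_0+|w^\top|_1)/\tau.\tag{4.16}$$

Apply Lemma 4 to (4.12), using (4.13) and the first bound in (4.16). The terms containing $w^\perp$ are absorbed. By (2.2), what remains is

$$\tau^{-1/2}|w^\perp|_0+\ell_\tau^{-1}|w^\perp|_1\lesssim\eta+|w^\top|_1.\tag{4.17}$$

For $\varphi=P_h\varphi$, (2.8) and (4.4) give

$$|a(w^\perp,\varphi)|\lesssim|w^\perp|_0\|\varphi\|_{W^{1,1}},\qquad |b_x(w,\varphi)|\lesssim\eta(|w^\perp|_0+\eta|w^\top|_0)\|\varphi\|_{L^1}.$$

Lemma 6, with (4.1), (4.2) and (2.7), therefore yields

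$$|w^\top|_1\lesssim\ell(\eta^2+|w^\perp|_0+\eta|w|_1)+\frac\eta\tau(|w^\perp|_0+\eta|w^\top|_0).$$

Bound $|w^\perp|_1$ by (4.17) and absorb the terms containing $w^\top$:

$$|w^\top|_1\lesssim\ell\ell_\tau\eta^2+(\ell+\eta/\tau)|w^\perp|_0.\tag{4.18}$$

Since $(\ell+\eta/\tau)\sqrt\tau=o(1)$, (4.17) and (4.18) imply $|w^\top|_1\le\eta$.

**Step 3: the new projection.** For both methods we now have

$$|w^\perp|_0\lesssim\tau\eta/\sqrt\lambda\lesssim\tau,\qquad |w^\top|_1\lesssim\eta,\qquad \tau+|w|_1\lesssim\tau\ell_\tau\eta/\lambda.\tag{4.19}$$

In particular the new vertices lie in the tubular neighbourhood of $\Gamma(t_{k+1})$.

Let $Z(p,t)=p-\Pi(p,t)$, with space-time derivative $Z'$. This function vanishes along the trajectories of $V$, and its spatial derivative on $\Gamma$ is $Q$. Thus $Z'(y_i,t_k)(\tau V_i+w_i,\tau)=w_i^\perp$, and

$$r_i=\int_0^1\big[Z'(y_i+e_i+s(\tau V_i+w_i),t_k+s\tau)-Z'(y_i,t_k)\big](\tau V_i+w_i,\tau)\,ds.$$

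This is a bilinear expression in $(\tau,w_i)$ and $(\tau,w_i,e_i)$, with coefficients smooth in $(y_i,e_i,w_i,\tau)$. Estimating its values, and its differences at adjacent vertices, gives

$$|r|_0\lesssim(\tau+|w|_0)(\tau+|w|_0+|e|_0),\qquad |r|_1\lesssim(\tau+|w|_1)(\tau+|w|_0+|e|_1).$$

By (4.19) and (2.1),

$$|r|_1\lesssim\frac{\tau\ell_\tau\eta^2}{\lambda}\lesssim\frac{\tau\eta}{\sqrt\lambda},\qquad \frac{|r|_0}{\tau}\lesssim\min\{(1+v)\eta,\ (1+v)D+\tau v^2\}.\tag{4.20}$$

Together with (4.14) and (4.18), this proves (4.7), (4.8) and the bounds on $e^{k+1}$ and $r$.

**Step 4: the error equation.** By (2.4), (2.6) and (2.9), the functional $a(U,Q_h\,\cdot)-a(U,\cdot)$ is admissible. By Lemma 7, so is $F(Q_h\,\cdot)+a(U,\cdot)$. Substituting $w^\perp=e^{k+1}-e^k-r$ in (4.12) gives (4.9), with

$$R^k=\big[F(Q_h\,\cdot)+a(U,\cdot)\big]+F_m+F_a+\tau^{-1}m(r,\cdot)+a(r,\cdot).$$

In (4.13), the first coefficient is $O(\sqrt\lambda\,\eta)$. The second is $O(\eta)$, and is also at most $\tau v\le\tau+\tau v^2$. Now (4.15), (4.16) and (4.20) give (4.10) and (4.11). ∎

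## 5. Estimates over many steps

Assume that levels $0,\dots,N$ are good and $t_{N+1}\le T$. Put $\eta_*=\max_{k\le N}\eta_k$ and

$$\beta=0\ \ \text{(Dziuk)},\qquad \beta=\max_{k\le N}\sqrt{t_{k+1}}\,v_k\ \ \text{(BGN)},\qquad \kappa_k=1+\frac\beta{\sqrt{t_{k+1}}}.$$

Then $1+v_k\lesssim\kappa_k$; for Dziuk's method this follows from (4.7) and (2.1). Summing (4.6) gives

$$\theta_{k,k+1}\lesssim\tau\kappa_k,\qquad \theta_{kN}\lesssim(t_N-t_k)\kappa_N.\tag{5.1}$$

We freeze the operators $A$ and $S$ at level $N$. Define $p\in S_h^n$ by $m_N(Ap,\cdot)=a_N(\rho^N,\cdot)$. By (2.3) and Lemmas 4 and 5,

$$|p|_1+|S^jp|_1\le C(\Lambda)h\qquad(j\ge1).\tag{5.2}$$

For this construction only, let $m_{N+1}$ mean $m_N$. Define $\hat e^k$ by $m_N(\hat e^k,\cdot)=m_k(e^k,\cdot)$. Then $\hat e^0=0$, $\hat e^N=e^N$ and $\hat e^{N+1}=e^{N+1}$. Equation (4.9) becomes

$$\tau^{-1}(\hat e^{k+1}-\hat e^k)+A(\hat e^{k+1}+p)=f^k=f_0^k+f_1^k+f_2^k,$$

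where

$$\begin{aligned}f_0^k&=R_0^k+m_N(e^{k+1},\cdot)+\tau^{-1}(m_{k+1}-m_k)(e^{k+1},\cdot),\\ f_1^k&=R_1^k+(a_N-a_k)(e^{k+1}+\rho^k,\cdot)+a_N(\rho^N-\rho^k,\cdot),\\ f_2^k&=A(\hat e^{k+1}-e^{k+1}).\end{aligned}$$

By (2.10), (3.3), (5.1) and Lemma 8,

$$\begin{gathered}|f_0^k|_0\lesssim\kappa_k\eta_*,\qquad |f_1^k|_{-1}\lesssim\big(\sqrt\lambda+(t_N-t_k)\kappa_N\big)\eta_*,\\ |f_2^k|_{-2}\lesssim(t_N-t_k)\kappa_N\eta_*.\end{gathered}\tag{5.3}$$

No bound on $\nabla e^{N+1}$ is used here, and $f_2^N=0$. For $0\le J\le N$, Duhamel's formula reads

$$e^{N+1}+p=S^{N+1-J}(\hat e^J+p)+\tau\sum_{k=J}^NS^{N+1-k}f^k.\tag{5.4}$$

**Lemma 9 (velocity).** For small $h$ we have $\beta\le\ell^{-1/2}$, and at every step $k\le N$,

$$|e^{k+1}-e^k|_0+|w^\perp|_0\lesssim\tau\ell\eta_*/\sqrt{t_{k+1}}.\tag{5.5}$$

*Proof.* Subtracting the Duhamel formulas for $\hat e^{N+1}$ and $\hat e^N$, both started at 0, gives

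$$\frac{e^{N+1}-e^N}\tau=-AS^{N+1}p-\tau\sum_{k<N}AS^{N+1-k}f^k+Sf^N.$$

Put $s_k=t_{N+1}-t_k+h^2$. By Lemma 5, (5.2) and (5.3), the maximum norm of the right-hand side is at most a constant times

$$\frac h{\sqrt{t_{N+1}}}+\eta_*\sum_{k<N}\tau\Big(\frac{\kappa_k+\kappa_N}{s_k}+\frac{\sqrt\lambda}{s_k^{3/2}}\Big)+\kappa_N\eta_*\ \lesssim\ \frac{\ell(1+\beta)\eta_*}{\sqrt{t_{N+1}}}.$$

Here we used

$$\sum\tau s_k^{-1}\lesssim\ell,\qquad \sum\tau s_k^{-1}t_{k+1}^{-1/2}\lesssim\ell\,t_{N+1}^{-1/2},\qquad \sum\tau s_k^{-3/2}\lesssim\lambda^{-1/2}.$$

The same argument applies at every earlier step. Since $|r|_0\lesssim\tau\kappa_k\eta_*$, we obtain (5.5) with an extra factor $1+\beta$.

For BGN, insert this in (4.8). By (2.2),

$$\beta\lesssim(1+\beta)\big(\ell\ell_\tau\eta_*^2/\tau+\ell^2\eta_*\big)=(1+\beta)\,o(\ell^{-1/2}).$$

Hence $\beta\le\ell^{-1/2}$ for small $h$. ∎

**Lemma 10 (distance).** For small $h$,

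$$\max_{k\le N}|e^k|_0\lesssim\delta:=\tau+(\sqrt\lambda+\ell h)\eta_*.$$

*Proof.* Fix $1\le J\le N$ and a vertex $\xi_0=y_i^J$. We test the error equation componentwise with Huisken's backward heat kernel [15],

$$\Psi(\xi,t)=s(t)^{-d/2}\exp\Big(-\frac{|\xi-\xi_0|^2}{4s(t)}\Big),\qquad s(t)=t_J-t+\lambda.$$

Let $k<J$ and $t\in[t_k,t_{k+1}]$. Write $s=s(t_k)\simeq s(t)$ and $\Psi_k=\Psi(\cdot,t_k)$.

The $j$th spatial derivatives of $\Psi$ have $L^1(\Gamma(t_k))$ norm $O(s^{-j/2})$, and a time derivative counts as two spatial ones. These bounds persist after taking local suprema over ambient balls of radius $O(\sqrt s)$.

On $\Gamma(t_k)$,

$$(\partial_t+\Delta)\Psi=H\cdot\nabla_{\mathbb R^n}\Psi-\frac{|Q(\xi-\xi_0)|^2}{4s(t)^2}\Psi.$$

Since $\xi_0$ lies within $O(s)$ of $\Gamma(t_k)$, we have $|Q(\xi-\xi_0)|\lesssim|\xi-\xi_0|^2+s$. Hence

$$\|(\partial_t+\Delta)\Psi\|_{L^1}\lesssim s^{-1/2}.\tag{5.6}$$

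Let $\Phi^k=(e^k,\Psi_k)_k$, so that $\Phi^0=0$. We have $|Y^{k+1}-Y^k|_1\lesssim\tau\kappa_k\lesssim\sqrt s$, and therefore

$$\Phi^{k+1}=(e^{k+1},\Psi_{k+1})_k+O(\tau\kappa_ks^{-1/2}|e^{k+1}|_0).$$

By (5.6) and $\|\nabla(\Psi(\cdot,t)-\Psi_k)\|_{L^1}\lesssim\tau s^{-3/2}$,

$$(e^{k+1},\Psi_{k+1}-\Psi_k)_k=\tau a_k(e^{k+1},\Psi_k)+O\big(\tau s^{-1/2}|e^{k+1}|_0+\tau^2s^{-3/2}\eta_*\big).$$

Also $\tau a_k(\rho^k,\Psi_k)=-\tau(\rho^k,\Delta\Psi_k)_k=O(\tau h^2/s)$. Up to these errors, $\Phi^{k+1}-\Phi^k$ equals

$$(e^{k+1}-e^k,\Psi_k)_k+\tau a_k(e^{k+1}+\rho^k,\Psi_k).$$

Replace $\Psi_k$ by $I_h\Psi_k$ and the $L^2$ product by $m_k$. The interpolation error is $O(h^2/s)$ in $L^1$ and $O(h/s)$ in $W^{1,1}$. With (2.5), the replacement costs

$$O\big(\tau h\eta_*/s+hs^{-1/2}|e^{k+1}-e^k|_0\big).$$

By (4.9), the resulting expression is $\tau R^k(I_h\Psi_k)$. Using (4.11) and (5.5), we arrive at

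$$\frac{|\Phi^{k+1}-\Phi^k|}\tau\lesssim\frac{\kappa_k}{\sqrt s}\big(|e^k|_0+|e^{k+1}|_0+\tau+\sqrt\lambda\,\eta_*\big)+\frac{h\eta_*}s+\frac{\tau\eta_*}{s^{3/2}}+\frac{\ell h\eta_*}{\sqrt{s\,t_{k+1}}}+\tau v_k^2.$$

We have $\sum\tau v_k^2\lesssim1$. For Dziuk's method this holds because $v_k\lesssim1$, and for BGN the sum is $O(\beta^2\ell)$. After multiplication by $\tau$ and summation over $k<J$, the terms not containing $|e^k|_0$ or $|e^{k+1}|_0$ therefore contribute $O(\delta)$.

At the final level,

$$\Phi^J=e_i^J\int_{\Gamma(t_J)}\Psi_J+O(\sqrt\lambda\,\eta_*),\qquad \int_{\Gamma(t_J)}\Psi_J\gtrsim1.$$

Taking the maximum over $i$ gives

$$|e^J|_0\lesssim\delta+\sum_{k<J}\frac{\tau\kappa_k}{\sqrt{t_J-t_k}}\big(|e^k|_0+|e^{k+1}|_0\big).$$

For $1\le\Theta\le1/\tau$,

$$\sum_{k<J}\frac{\tau\kappa_k}{\sqrt{t_J-t_k}}\exp(-\Theta(t_J-t_{k+1}))\lesssim\Theta^{-1/2}+\beta.$$

Fix $\Theta$ large. Since $\beta=o(1)$, the sum is absorbed in the norm $\max_{J\le N}\exp(-\Theta t_J)|e^J|_0$. ∎

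**Lemma 11 (slope).** There are $C_1=C_1(\Lambda)\ge1$ and $C_2=C_2(\Lambda,B)\ge1$ such that, for small $h$,

$$\eta_{N+1}\le C_1h+C_2\tau+\tfrac12\eta_*.$$

*Proof.* Fix a window length $\vartheta\in(0,1)$, and take $h$ so small that $\tau\le\vartheta$. If $t_{N+1}\le2\vartheta$, use (5.4) with $J=0$, where $\hat e^0=0$. Otherwise choose $J$ with $\vartheta\le t_{N+1}-t_J\le2\vartheta$.

Put $s_k=t_{N+1}-t_k+h^2$. By Lemma 5 and (5.3), the $|\cdot|_1$ norm of the sum in (5.4) is at most a constant times

$$\eta_*\sum_{k=J}^N\tau\Big(\frac{\kappa_k+\kappa_N}{\sqrt{s_k}}+\frac{\sqrt\lambda}{s_k}\Big)+\ell\sqrt\lambda\,\eta_*\ \lesssim\ (\sqrt\vartheta+\beta+\ell\sqrt\lambda)\eta_*.$$

The separate term on the left accounts for $\tau Sf_1^N$. By Lemmas 5 and 10, $|S^{N+1-J}\hat e^J|_1\lesssim\vartheta^{-1/2}\delta$. With (5.2),

$$|e^{N+1}|_1\le C(\Lambda)h+C\vartheta^{-1/2}\tau+C\big(\sqrt\vartheta+\beta+\ell\sqrt\lambda+\vartheta^{-1/2}(\sqrt\lambda+\ell h)\big)\eta_*,$$

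where $C=C(\Lambda,B)$. Choose $\vartheta$ with $C\sqrt\vartheta\le1/4$, and then take $h$ small. ∎

## 6. Proofs of Theorems 1 and 2

**Regular meshes are good.** Given $\Lambda$, choose the constants in the order

$$C_1=C_1(\Lambda),\qquad B=2C_1+1,\qquad C_2=C_2(\Lambda,B),\qquad E=2\max(C_1,C_2),$$

and then take $h$ small. Suppose $x^0,\dots,x^N$ are $\Lambda$-regular. We show by induction that these levels are good and that

$$\eta_k\le2C_1h+2C_2\tau.\tag{6.1}$$

First, (6.1) implies (2.1), because $\ell_\tau h\le\sqrt\lambda$ and $\ell_\tau\tau=o(\sqrt\lambda)$. Since $e^0=0$, level 0 is good and satisfies (6.1).

Suppose the claim holds through level $k$. Lemma 11 gives (6.1) at level $k+1$. By (4.6), (4.7) and Lemma 9, $|Y^{k+1}-Y^k|_1\lesssim\sqrt\tau$. So $Y^{k+1}\circ(Y^k)^{-1}$ differs from the inclusion $\Gamma(t_k)\subset\mathbb R^n$ by a map with small Lipschitz constant. It is therefore a bi-Lipschitz injection into $\Gamma(t_{k+1})$. It is onto, by invariance of domain and connectedness. Thus level $k+1$ is good if its mesh is $\Lambda$-regular.

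Now (6.1), (2.3) and Lemma 10 give (1.3), because

$$\tau+(\sqrt\lambda+\ell h)(h+\tau)\lesssim\tau+\ell h^2.$$

Since $QV=H$, (5.5) gives (1.4). This proves Theorem 1(c), and the same conditional statement for BGN.

**The meshes stay regular.** Let $X(\cdot,t):\Gamma(0)\to\Gamma(t)$ be the flow of $V$, and let $X_h^k\in S_h^n$ have nodal values $X(x_i^0,t_k)$. For small $h$, all $X_h^k$ are $\Lambda_*$-regular, where $\Lambda_*\ge1$ depends only on the flow. Take $\Lambda=2\Lambda_*$.

Suppose $x^0,\dots,x^N$ are $\Lambda$-regular and $t_{N+1}\le T$. By the first part of the proof, $x^{N+1}$ exists and satisfies (6.1). Extend $V$ smoothly to the ambient space. Then

$$X_h^{k+1}=X_h^k+\tau I_hV(X_h^k,t_k)+O(\tau^2)\quad\text{in }W^{1,\infty}.$$

Subtracting this from (4.6) gives

$$|y^{k+1}-X_h^{k+1}|_1\le(1+C\tau)|y^k-X_h^k|_1+C\tau^2+C\tau v_k.$$

By Gronwall's inequality and (6.1),

$$|x^{N+1}-X_h^{N+1}|_1\lesssim h+\tau+\sum_{k\le N}\tau v_k.\tag{6.2}$$

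If the left-hand side, measured on $M$, is at most $1/(2\Lambda_*)$, then $x^{N+1}$ is $\Lambda$-regular and the induction continues.

For BGN, the sum in (6.2) is $O(\beta)=o(1)$. This proves Theorem 2.

For Dziuk's method, (4.7) and (6.1) bound (6.2) by

$$C\,t_{N+1}\frac{\log(2+\tau/h^2)}{\sqrt{1+\tau/h^2}}+o(1).$$

The fraction tends to 0 as $\tau/h^2\to\infty$, which proves Theorem 1(a). It is always at most 1, which proves Theorem 1(b).

**The semidiscrete method.** For fixed $h$, this is a smooth ODE on the open set of nondegenerate meshes, and (1.1) is a consistent one-step method for it. As $\tau\to0$, the discrete solutions and their difference quotients converge uniformly on compact intervals of existence.

Our constants and our threshold for $h$ do not depend on $\tau$. Part (c), applied with $2\Lambda$, therefore passes to the limit. So do the bounds of part (b). They keep the ODE solution in a compact set of nondegenerate meshes, so it exists up to $T_0$. ∎

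## 7. Proof of Proposition 3

Inscribe a $2J$-gon in the unit circle, with arcs alternately $\theta/2$ and $3\theta/2$, where $\theta=\pi/J\simeq h$. By uniqueness, the scheme preserves the dihedral symmetry. The polygon is thus determined by its two edge lengths $q_1,q_2$, and the edge directions are fixed.

Let $\mathsf t_1,\mathsf t_2$ be the incoming and outgoing unit tangents at a vertex $x$. Then

$$x\cdot\mathsf t_1=q_1/2,\qquad x\cdot\mathsf t_2=-q_2/2,\qquad \mathsf t_1\cdot\mathsf t_2=c:=\cos\theta.$$

Write the new signed lengths as $q_i(1+u_i)$. The lumped scheme is

$$\frac{q_1+q_2}{2\tau}(x^{\rm new}-x)=(1+u_2)\mathsf t_2-(1+u_1)\mathsf t_1.$$

Taking scalar products with $\mathsf t_1$ and $-\mathsf t_2$ gives

$$\frac{(q_1+q_2)q_i}{4\tau}u_i+u_i-cu_j=-(1-c),\qquad\{i,j\}=\{1,2\}.\tag{7.1}$$

Suppose the meshes are $\Lambda$-regular up to time $T$, for a fixed $\Lambda$ and a sequence $h\to0$. Then $q_i\simeq h$. Equation (7.1), for the index with the larger $|u_i|$, gives $|u_1|+|u_2|\lesssim\tau$.

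Subtracting the two equations shows that $q_2-q_1$ changes by $O(\tau^2/h)$ in one step. Its total change is $O(\tau/h)=o(h)$. Hence $q_2-q_1=\theta(1+o(1))$ throughout.

By Theorem 1(c) the perimeter converges, so at the last step

$$q_1+q_2=2\theta\sqrt{1-2T}\,(1+o(1)).$$

Since $q_2-q_1<q_1+q_2$, this forces $T\le3/8$, a contradiction.

In the semidiscrete case the equations are $(q_1+q_2)\dot q_i=-4(1-c)$. So $q_2-q_1$ is constant and $(q_1+q_2)^2$ decreases at the rate $16(1-c)$. The short edges vanish at the time

$$\frac{q_1(0)q_2(0)}{4(1-c)}\longrightarrow\frac38,$$

whereas the circle is smooth until time $1/2$.

For the torus, take the product of this polygon with a regular $2J$-gon, and cut the rectangles by parallel diagonals. Let $\mathsf M_i,\mathsf A_i$ be the lumped mass and stiffness matrices of the two factors. The lumped mass matrix of the product is $\mathsf M_1\otimes\mathsf M_2$. By the cotangent formula, its stiffness matrix is $\mathsf A_1\otimes\mathsf M_2+\mathsf M_1\otimes\mathsf A_2$. The product of the two polygonal solutions therefore solves the surface scheme, and it degenerates with its first factor. ∎
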